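\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\bdy}{\partial}
\DeclareMathOperator{\Fix}{Fix}

\title[Hyperbolic manifolds without strongly irreducible splittings]{Hyperbolic 3--manifolds without strongly irreducible Heegaard splittings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cut a closed, irreducible 3--manifold along an incompressible surface $F$ of genus at least two, and reglue by a product of powers of Dehn twists. We construct a sequence of curves, depending only on the genus of $F$, such that for almost every choice of powers the new manifold has no strongly irreducible Heegaard splitting of any genus. When $F$ separates, every Heegaard splitting is then an amalgamation along $F$. In particular there are closed hyperbolic 3--manifolds without strongly irreducible splittings. We also show that large distance in the curve complex is not enough: gluing two fixed simple manifolds by arbitrarily high powers of a pseudo-Anosov map can produce strongly irreducible splittings.
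\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Casson and Gordon \cite{CG}, the irreducible Heegaard splittings of a closed non-Haken 3--manifold are all strongly irreducible. A Haken manifold has a second source of splittings. If $X$ and $Y$ have incompressible boundary $F$, then splittings of $X$ and $Y$ can be amalgamated to give a splitting of $X\cup_\varphi Y$, for any gluing map $\varphi$. Here we ask whether, for complicated $\varphi$, these are the only splittings.

When $F$ is a torus the answer is yes. Bachman, Schleimer and Sedgwick \cite[Theorem 4.1]{BSS} associate finite sets of slopes to $X$ and $Y$. They prove that if $\varphi$ keeps these sets apart in the Farey graph, then $X\cup_\varphi Y$ has no strongly irreducible splitting. Cooper and Scharlemann \cite{CS} had found the same behavior for torus bundles, and Bachman, Derby-Talbot and Sedgwick \cite{BDS2} treat gluings along several tori.

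In higher genus the basic result is due to Lackenby \cite{La}.

\medskip
\noindent\textbf{Theorem.} {\sl Suppose $X$ and $Y$ are simple, with boundary $F$ of genus at least two, and $\psi\colon F\to F$ is pseudo-Anosov. For large $k$, every minimal genus Heegaard splitting of $X\cup_{\psi^k}Y$ is an amalgamation.}
\medskip

Souto \cite{So}, Li \cite{Li1} and Bachman \cite{Ba3} replaced the power of $\psi$ by a condition on distance in the curve complex. Bachman and Schleimer \cite{BS} proved a version for surface bundles. In all of these theorems a bound on the genus of the splitting is chosen first, and the gluing must be complicated in comparison with that bound. For any one manifold they leave open what happens in high genus. Our main result has no such bound. The following is a special case of Theorem~\ref{t:main}, in which $\tau_j$ denotes the Dehn twist about $c_j$.

\medskip
\noindent\textbf{Theorem \ref{t:main}$'$.} {\sl Every closed orientable surface $F$ of genus at least two carries a sequence of curves $c_1,\dots,c_m$ with the following property. Let $X$ and $Y$ be compact, orientable, irreducible 3--manifolds with incompressible boundary identified with $F$. Then there is an $N$ such that, whenever
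\[\varphi=\tau_1^{n_1}\cdots\tau_m^{n_m}\quad\text{with all } n_j\ge N,\]
the manifold $X\cup_\varphi Y$ has no strongly irreducible Heegaard splitting. Every Heegaard splitting of it is an amalgamation of splittings of $X$ and $Y$, and every incompressible surface in it can be isotoped off $F$.}
\medskip

The full theorem allows $F$ to be non-separating, and holds for a set of exponents of density one in $\ZZ^m$. The manifolds of \cite{BSS,CS,BDS2} all contain essential tori. Ours need not, and we know of no earlier hyperbolic example.

\medskip
\noindent\textbf{Corollary \ref{c:hyp}.} {\sl There are closed hyperbolic 3--manifolds with no strongly irreducible Heegaard splitting. Indeed, for each $g\ge2$ there is a hyperbolic surface bundle with fiber of genus $g$ whose only connected incompressible surface is the fiber, and all of whose Heegaard splittings are obtained from the standard one of genus $2g+1$ by stabilization.}
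\medskip

One would expect to be able to state Theorem~\ref{t:main} in terms of distance, as in the torus case. Our second result shows that this cannot be done.

\medskip
\noindent\textbf{Theorem \ref{t:pA}.} {\sl For each $g\ge2$ there are simple 3--manifolds $X$ and $Y$ with boundary $F$ of genus $g$, and a pseudo-Anosov map $\psi$ of $F$, such that $X\cup_{\psi^k}Y$ has a strongly irreducible Heegaard splitting for infinitely many $k>0$.}
\medskip

The maps $\psi^k$ carry any finite set of curves arbitrarily far from any other \cite{MM}. So the direct analogue of \cite[Theorem 4.1]{BSS} fails in every genus above one, and the restriction on the genus of the splitting in Lackenby's theorem cannot be dropped.

To prove Theorem~\ref{t:main} we regard the twists as Dehn surgery on a link in $F\times I$. Agol \cite{Ag} and Li \cite{Li2} used such links, together with Hatcher's theorem on boundary slopes \cite{Hat}, to build small manifolds. Rieck and Sedgwick \cite{RS} controlled Heegaard surfaces of all genera in fillings of a single cusp. Our main new tool is a link, called a \emph{barrier}, such that any surface in $F\times I$ avoiding it has a complementary region carrying all of $\pi_1(F)$. This property survives arbitrary twisting (Section~\ref{s:barriers}). A strongly irreducible Heegaard surface that avoids a barrier must therefore compress near it, and the side on which it compresses gives a label, much as in \cite[Section 3]{BSS}. Hatcher's argument (Section~\ref{s:slopes}) lets us extend the label to every position of the surface. The label never changes during an isotopy, yet it differs at the two ends of a sweepout (Section~\ref{s:labels}).

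\section{Definitions}

Manifolds and surfaces are compact and orientable, apart from universal covers.

\subsection{Compressions}
Closed incompressible surfaces may be disconnected, but have no sphere components. A 3--manifold is \emph{simple} if it is irreducible, has incompressible boundary, and contains no essential annulus or torus.

A properly embedded separating surface is \emph{strongly irreducible} if it compresses to both sides, but has no disjoint compressing disks on opposite sides. It is \emph{$\bdy$--strongly irreducible} if the same holds with boundary-compressing disks allowed alongside compressing disks.

We use the following standard fact; see \cite[Section 4]{BSS}. Let $Q$ be a connected surface, other than an annulus, whose boundary consists of essential curves on boundary tori. Then a boundary-compressing disk $E$ for $Q$ gives rise to a compressing disk $\widehat E$ on the same side, lying as close as we like to the union of $E$ and the boundary. This disk is the \emph{banding} of $E$.

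\subsection{Heegaard splittings}
A \emph{Heegaard surface} divides a manifold into compression bodies $V$ and $W$, and is the positive boundary of both. A closed, connected, incompressible surface in a compression body $V$ is parallel to a component of $\bdy_-V$.

By Scharlemann and Thompson \cite{ST2}, an irreducible splitting of a closed manifold can be \emph{untelescoped}. That is, there is a possibly empty incompressible surface, the \emph{thin surface}, cutting the manifold into pieces with strongly irreducible splittings whose amalgamation \cite{Schu} is the given one.

\begin{lemma}[Scharlemann \cite{Sc}]\label{l:nonest}
Let $H$ be a strongly irreducible Heegaard surface. An essential curve on $H$ that bounds an embedded disk transverse to $H$ also bounds a compressing disk for $H$.
\end{lemma}

\subsection{Normal and almost normal surfaces}
Triangulations need not be simplicial. A surface is \emph{normal} if it meets each tetrahedron in triangles and quadrilaterals. It is \emph{almost normal} if there is in addition one exceptional piece. This piece is an octagon, or a pair of normal disks joined by a tube, or a pair joined by a band along the boundary of the manifold.

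\begin{theorem}\label{t:normal}
Let $Z$ be a triangulated irreducible 3--manifold with incompressible boundary.
\begin{enumerate}
\item \textup{(Haken \cite{Hak1})} An incompressible, boundary-incompressible surface in $Z$ with no sphere or disk components is isotopic to a normal surface.
\item \textup{(Bachman \cite[Corollary 8.9]{Ba1}; Bachman, Derby-Talbot and Sedgwick \cite{BDS1})} A separating surface in $Z$ that is both strongly irreducible and $\bdy$--strongly irreducible is isotopic to an almost normal surface.
\end{enumerate}
\end{theorem}

\subsection{Twisting along a surface}\label{s:twist}
The following notation is used through Section~\ref{s:labels}. Let $M$ be a closed, connected, irreducible 3--manifold. Let $F\subset M$ be a closed, connected, incompressible surface of genus at least two, and let $c_1,\dots,c_m$ be essential simple closed curves on $F$. For $\nn=(n_1,\dots,n_m)\in\ZZ^m$, let $M(\nn)$ be the result of cutting $M$ along $F$ and regluing by $\tau_1^{n_1}\cdots\tau_m^{n_m}$. This manifold is irreducible, and $F$ is incompressible in it.

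Take a collar $F\times[0,m+1]\subset M$, and let $Z$ be the exterior of the curves $c_j\times\{j\}$. On the $j$th boundary torus $T_j$ let $\lambda_j$ be the slope of the level surface and $\mu_j$ the meridian. We orient these so that $M(\nn)$ is obtained from $Z$ by filling along the slopes $\mu_j-n_j\lambda_j$, which we call the \emph{filling slopes}. The bases $(\lambda_j,\mu_j)$ are then all positive, or all negative, for the orientation of $\bdy Z$.

Let $L\subset M(\nn)$ be the union of the cores of the filling solid tori. The collar is still a product after surgery. Projected to the bottom of this product, the $j$th component of $L$ is homotopic to
\[\hat c_j=\tau_1^{n_1}\cdots\tau_{j-1}^{n_{j-1}}(c_j).\]
We call the $\hat c_j$ the \emph{twisted curves} of the sequence. Since no component of $L$ is null-homotopic, $Z$ is irreducible. It contains $F$, so it is not a solid torus, and hence its boundary is incompressible.

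\section{Building barriers}\label{s:barriers}

We consider actions of $\pi_1(F)$ on simplicial trees, without inversions. A curve or connected subsurface of $F$ is \emph{elliptic} if its fundamental group fixes a point. We use two facts from Serre \cite[Section I.6.5]{Se}. First, if $\alpha$, $\beta$ and $\alpha\beta$ each fix a point, then $\alpha$ and $\beta$ have a common fixed point. Second, finitely many subtrees that meet pairwise have a common point. This is the \emph{Helly property}.

\begin{define}
Let $\Sigma\subset F$ be a connected subsurface with essential boundary and $\chi(\Sigma)<0$. Consider a finite sequence of essential curves in $\Sigma$, where boundary parallel curves are allowed. The sequence is a \emph{barrier for $\Sigma$} if the following holds for every choice of exponents and every action on a tree: if all the twisted curves are elliptic, then $\Sigma$ is elliptic.
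\end{define}

\begin{lemma}\label{l:barrier}
Every such subsurface, and in particular $F$ itself, has a barrier.
\end{lemma}

\begin{proof}
We induct on the number of curves in a pants decomposition of $\Sigma$. If $\Sigma$ is a pair of pants, take its three boundary curves. They equal their twisted curves, and the first fact above applies. Now assume $\Sigma$ is not a pair of pants.

\begin{claim}\label{c:helly}
There are essential, non-peripheral curves $a,b\subset\Sigma$ such that, for any action, $\Sigma$ is elliptic as soon as all components of $\Sigma- a$ and $\Sigma- b$ are elliptic.
\end{claim}

\begin{proof}
Suppose $\Sigma$ has positive genus. Choose $a$ and $b$ meeting once. Then $\pi_1(\Sigma)$ is generated by loops $\alpha,\beta$ parallel to $a,b$, together with the fundamental group $G$ of the complement of a neighborhood of $a\cup b$. Here $[\alpha,\beta]\in G$. The groups $\langle G,\alpha\rangle$ and $\langle G,\beta\rangle$ are carried by $\Sigma-a$ and $\Sigma-b$. So $\Fix G$ meets both $\Fix\alpha$ and $\Fix\beta$.

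Since $\alpha$, $\beta\alpha^{-1}\beta^{-1}$ and their product all have fixed points, $\Fix\alpha$ meets $\beta(\Fix\alpha)$. Thus $\Fix\alpha$ contains $p$ and $\beta p$ for some $p$. The midpoint of $[p,\beta p]$ is fixed by both $\alpha$ and $\beta$. By the Helly property, $G$, $\alpha$ and $\beta$ have a common fixed point.

Suppose instead that $\Sigma$ is planar, with boundary loops satisfying $\delta_1\cdots\delta_k=1$, where $k\ge4$. Let $a$ and $b$ represent $\delta_1\delta_2$ and $\delta_2\delta_3$. Put $A_i=\Fix\delta_i$ for $i\le3$, and $A_4=\Fix\langle\delta_4,\dots,\delta_k\rangle$. By hypothesis $A_i$ meets $A_{i+1}$, with indices taken modulo four. If $A_1$ meets $A_3$, then $A_1\cap A_3\cap A_4\ne\emptyset$. If not, then $A_2$ and $A_4$ both contain the segment joining $A_1$ to $A_3$, and so $A_1\cap A_2\cap A_4\ne\emptyset$. In either case all but one of the $\delta_i$ have a common fixed point, and they generate $\pi_1(\Sigma)$.
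\end{proof}

By induction the components of $\Sigma-a$ and $\Sigma-b$ have barriers. Concatenate these, putting the barriers for the components of $\Sigma-a$ first. Fix exponents and an action in which all twisted curves are elliptic. Let $\phi$ be the product of the powers of twists belonging to $\Sigma-a$.

Each of those twists preserves each component $\Sigma'$ of $\Sigma-a$. Hence $\phi(\Sigma')=\Sigma'$ is elliptic. Likewise each remaining twist preserves each component $\Sigma''$ of $\Sigma-b$. Applying the barrier property to the action precomposed with the preceding twists, we find that $\phi(\Sigma'')$ is elliptic. Now apply Claim~\ref{c:helly} to the action precomposed with $\phi$. It shows that $\phi(\Sigma)=\Sigma$ is elliptic.
\end{proof}

Suppose a run $c_i,\dots,c_k$ of consecutive terms of our sequence is a barrier for $F$. The part $B$ of the surgered collar between levels $i-\frac13$ and $k+\frac13$ is called a \emph{block}. It is homeomorphic to $F\times I$, and the components of $L\cap B$ are homotopic to the twisted curves of the run.

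\begin{lemma}\label{l:block}
Let $M_0\subset M(\nn)$ be a connected submanifold whose boundary is empty or incompressible in $M(\nn)$, and let $B$ be a block in its interior. Let $S\subset M_0$ be a closed incompressible surface or a strongly irreducible Heegaard surface for $M_0$. Suppose that $S$ is transverse to $\bdy B$, that $S$ misses $L\cap B$, and that no curve in $S\cap B$ bounds a compressing disk for $S$. Then $S$ can be isotoped in $M_0$ to miss a level surface of $B$.
\end{lemma}

\begin{proof}
A curve of $S\cap\bdy B$ that is inessential in $\bdy B$ is also inessential in $S$, by incompressibility or by Lemma~\ref{l:nonest}. Take such a curve innermost in $\bdy B$. Replace the disk it bounds in $S$ by the disk it bounds in $\bdy B$, and push off $\bdy B$. Since $M_0$ is irreducible and no component of $S$ lies in a ball, this is an isotopy. It preserves the hypotheses, because the new disk misses $L$ and any curve can be pushed off that disk.

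So we may assume that every curve of $S\cap\bdy B$ is essential in $\bdy B$, and hence homotopically essential in $M(\nn)$. An essential curve of $S\cap B$ is now essential in $S$. By hypothesis, then, $S\cap B$ is incompressible in $B$.

The group $\pi_1(B)=\pi_1(F)$ acts on the tree dual to the preimage of $S\cap B$ in the universal cover of $B$. The components of $L\cap B$ miss $S$, so they are elliptic. By the barrier property $\pi_1(B)$ fixes a vertex. Thus some component $C$ of $B$ cut along $S$ has $\pi_1(C)\to\pi_1(B)$ onto. Since its frontier is incompressible, $C$ is irreducible and this map is an isomorphism. Therefore $C\cong F\times I$ by \cite[Theorem 10.6]{He}. The middle surface of $C$ misses $S$. It is closed and incompressible in $B$, so it is isotopic to a level surface \cite{Wa}.
\end{proof}

\section{Restricting boundary slopes}\label{s:slopes}

In this section we say which exponents are allowed. Fix a triangulation of $Z$ in which each $T_j$ has one vertex and three edges, of slopes $\lambda_j$, $\mu_j$ and $\lambda_j+\mu_j$. This choice does not depend on $\nn$.

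Call a properly embedded surface $P\subset Z$ \emph{tame} if it consists of normal disks and at most one octagon. Its \emph{weight vector} $w$ records its intersection numbers with the edges. Orient the essential curves of $P\cap T_j$ in parallel, and write their total class as $x_j\mu_j-t_j\lambda_j$ with $x_j\ge0$. We assign to $P$ a \emph{type}, consisting of the following data.

\begin{enumerate}
\item In a tetrahedron, let $A$, $B$, $C$ be the three sums of the weights of opposite edges. Up to order, a triangle contributes $(1,1,1)$ to these, a quadrilateral $(0,2,2)$, and an octagon $(4,2,2)$. At most one kind of non-triangular disk occurs, so two of $A,B,C$ are equal. We record such a pair for each tetrahedron.
\item Up to adding the same number to all three, the weights of the edges $\lambda_j,\mu_j,\lambda_j+\mu_j$ are given by one of
\[(x_j,\,t_j,\,x_j+t_j),\qquad (x_j,\,-t_j,\,x_j+t_j),\qquad (x_j,\,-t_j,\,-x_j-t_j).\]
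We record such a formula for each $j$.
\item We record the set $J=\{j : x_j\ne0\}$.
\end{enumerate}

There are finitely many types. For a type $\sigma$, let $\widetilde U_\sigma$ be the real span of the weight vectors of tame surfaces of that type. By (2), the $x_j$ and $t_j$ extend to linear functions on $\widetilde U_\sigma$. Let $U_\sigma\subset\RR^m$ be the image of $\widetilde U_\sigma$ under $x=(x_1,\dots,x_m)$.

The next lemma is a form of Hatcher's theorem \cite{Hat}; compare \cite{JS} and \cite{Ba1}. We include the short proof.

\begin{lemma}\label{l:form}
There is a symmetric bilinear form $q_\sigma$ on $U_\sigma$ such that
\[q_\sigma\bigl(x(w),x(w')\bigr)=\sum_j t_j(w)\,x_j(w')\qquad\text{for all } w,w'\in\widetilde U_\sigma .\]
\end{lemma}

\begin{proof}
Regard edge weights as linear functions on $\widetilde U_\sigma$. To an oriented face whose edges have weights $a,b,c$ in cyclic order, assign the alternating form
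\[a\wedge b+b\wedge c+c\wedge a=(a-b)\wedge(b-c).\]
Two adjacent edges of a tetrahedron lie in exactly one of its faces. Collecting terms, the sum of these forms over the oriented boundary of a tetrahedron is $\pm(A-B)\wedge(B-C)$. This vanishes by (1). Interior faces cancel in pairs, so the sum over $\bdy Z$ vanishes.

The two faces of $T_j$ induce the same cyclic order on its edges. For each of the three formulas in (2) we have $(a-b)\wedge(b-c)=t_j\wedge x_j$. Since the bases $(\lambda_j,\mu_j)$ are consistently oriented, we conclude that $\sum_j t_j\wedge x_j=0$. So $\sum_j t_j(w)x_j(w')$ is symmetric in $w$ and $w'$. It vanishes when $x(w')=0$, and therefore descends to $U_\sigma$.
\end{proof}

\begin{define}\label{d:sc}
Let $\Lambda_\sigma(\nn)$ be the self-adjoint operator on $U_\sigma$ that represents the form
\[\sum_j n_jx_jx_j'-q_\sigma(x,x')\]
with respect to the Euclidean inner product. We say $\nn$ is \emph{sufficiently complicated} if no $\Lambda_\sigma(\nn)$ has an eigenvalue in $[-1,1]$.
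\end{define}

\begin{remark}\label{r:most}
The finitely many forms $q_\sigma$ do not depend on $\nn$. So there is an $N$ such that $\nn$ is sufficiently complicated whenever all $n_j\ge N$. Also, adding $k$ to every $n_j$ adds $k$ to every eigenvalue. Hence each line parallel to $(1,\dots,1)$ contains a uniformly bounded number of exceptions, and the proportion of exceptions in $\ZZ^m\cap[-R,R]^m$ is $O(1/R)$.
\end{remark}

Call a properly embedded surface in $Z$ \emph{nearly meridional} if each of its essential boundary curves has intersection number at most one with the filling slope on its torus, and at least one of them has exactly the filling slope.

\begin{lemma}\label{l:notame}
Suppose $\nn$ is sufficiently complicated. Then no tame surface is nearly meridional. Consequently a connected, incompressible, nearly meridional surface in $Z$ is an annulus.
\end{lemma}

\begin{proof}
Suppose $P$ is tame and nearly meridional, of type $\sigma$. Its vector $x$ is nonzero. For $j\in J$, the number of essential curves of $P\cap T_j$ is at most $x_j$. Their total intersection number with the filling slope is $|n_jx_j-t_j|$. So $|n_jx_j-t_j|\le x_j$. Every $x'\in U_\sigma$ is supported on $J$, and thus
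\[\bigl|\langle\Lambda_\sigma(\nn)x,x'\rangle\bigr|=\Bigl|\sum_{j\in J}(n_jx_j-t_j)x'_j\Bigr|\le|x|\,|x'|.\]
Hence $|\Lambda_\sigma(\nn)x|\le|x|$, and there is an eigenvalue in $[-1,1]$. This proves the first statement.

A connected, incompressible, nearly meridional surface that is not an annulus is boundary-incompressible, by banding. It can therefore be made normal, contrary to the first statement.
\end{proof}

The second half of the next proof follows \cite[Lemma 4.8]{BSS}.

\begin{lemma}\label{l:ten}
Suppose $\nn$ is sufficiently complicated. Let $M_0\subset M(\nn)$ be a connected submanifold containing the collar, with boundary empty or incompressible in $M(\nn)$. Let $M_0=V\cup_SW$ be a Heegaard splitting, where $S$ meets the filling solid tori in more than ten meridian disks. Then $Q=S\cap Z$ is neither incompressible nor strongly irreducible in $Z_0=M_0\cap Z$.
\end{lemma}

\begin{proof}
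As $\bdy M_0$ is incompressible, any compressing or boundary-compressing disk in $Z$ for a surface in $Z_0$ can be moved into $Z_0$ without changing its boundary. So $Q$ is compressible in $Z_0$, by Lemma~\ref{l:notame}. Assume it is strongly irreducible.

Suppose first that $Q$ is also $\bdy$--strongly irreducible. Then $Q\cup\bdy_-V$ is a separating surface in $Z$ with both properties. By Theorem~\ref{t:normal} it is isotopic to an almost normal surface. Delete the tube or band, if there is one. Deleting a tube does not change the boundary. Deleting a band changes at most two boundary curves, and creates no essential curve of a new slope. We obtain a tame, nearly meridional surface, contrary to Lemma~\ref{l:notame}.

So there are disjoint disks $D\subset V$ and $E\subset W$, each a compression or a boundary compression of $Q$. A compressing disk that misses a boundary-compressing disk also misses its banding. Hence $D$ and $E$ are both boundary compressions. Let $Q'$ be the result of boundary-compressing $Q$ along both.

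A compressing disk for $Q'$ on the side of $V$ can be isotoped to be a compressing disk for $Q$ in $V$ that misses $E$. It then misses $\widehat E$, which is impossible. The same holds on the other side. So $Q'$ is incompressible, and hence so is each of its components.

Consider a torus $T_j$ that meets $Q$, and an annulus of $T_j\cap V$. Its core has the filling slope, misses $E$, and can be chosen to meet $D$ at most once. So the core meets $\bdy Q'$ at most twice. Since $Q'$ separates $Z_0$, it has an even number of essential boundary curves on $T_j$. Each therefore has intersection number at most one with the filling slope.

By Lemma~\ref{l:notame}, every component of $Q'$ with a boundary curve of filling slope is an annulus. As $Q'$ has at most three components, it has at most six such curves. But $D$ and $E$ meet at most four curves of $\bdy Q$. Thus $|\bdy Q|\le10$, a contradiction.
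\end{proof}

\section{Labelling Heegaard surfaces}\label{s:labels}

We can now state the main theorem in full. The notation is that of Section~\ref{s:twist}.

\begin{theorem}\label{t:main}
Suppose the sequence $c_1,\dots,c_m$ contains seven disjoint runs, each a barrier for $F$, and suppose $\nn$ is sufficiently complicated. Then:
\begin{enumerate}
\item Every closed incompressible surface in $M(\nn)$ can be isotoped off $F$.
\item The manifold $M(\nn)$ has no strongly irreducible Heegaard splitting.
\item In any untelescoping of an irreducible Heegaard splitting of $M(\nn)$, some component of the thin surface is isotopic to $F$. If $F$ separates, then every Heegaard splitting of $M(\nn)$ is an amalgamation of splittings of the two sides.
\end{enumerate}
\end{theorem}

Theorem~\ref{t:main}$'$ follows from this, by taking seven copies of the barrier of Lemma~\ref{l:barrier} and applying Remark~\ref{r:most}. The main step in the proof is the following.

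\begin{proposition}\label{p:label}
Assume the hypotheses of Theorem~\ref{t:main}. Let $M_0\subset M(\nn)$ be a connected submanifold containing $F$ in its interior, with boundary empty or incompressible in $M(\nn)$. If $M_0$ has a strongly irreducible Heegaard surface $H$, then $F$ is parallel to a component of $\bdy M_0$.
\end{proposition}

\begin{proof}
Suppose not. Then $H$ cannot be isotoped off $F$ in $M_0$. After an isotopy, $M_0$ contains the whole collar, and so it contains seven disjoint blocks. Put $Z_0=M_0\cap Z$. Both $M_0$ and $Z_0$ are irreducible.

A \emph{position} is a surface $S\subset M_0$ that is isotopic to $H$ and transverse to $L$. Its sides are named $V$ and $W$ by means of the isotopy. We take the filling solid tori thin enough to meet $S$ in meridian disks. The \emph{weight} of $S$ is $|S\cap L|$. Two positions are \emph{equivalent} if they are isotopic through positions.

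A \emph{disk for $S$} is a compressing disk $D$ for $S\cap Z_0$ in $Z_0$. If $\bdy D$ is essential in $S$, we call $D$ a \emph{$V$--disk} or a \emph{$W$--disk}, according to its side. Otherwise $\bdy D$ bounds a subdisk of $S$ that meets $L$, and we call $D$ \emph{reducing}. Replacing that subdisk by $D$ then gives a position $S/D$ of smaller weight.

We will give each position one label, $\mathbb V$ or $\mathbb W$, so that the following rules hold.
\begin{itemize}
\item[(a)] Equivalent positions have the same label.
\item[(b)] If $D$ is reducing, then $S$ and $S/D$ have the same label.
\item[(c)] A position with a $V$--disk is labelled $\mathbb V$, and one with a $W$--disk is labelled $\mathbb W$.
\end{itemize}

\begin{claim}\label{c:low}
The positions of weight at most ten can be labelled in this way.
\end{claim}

\begin{proof}
Let $S$ have weight at most ten, and perturb it to be transverse to the boundaries of the blocks. Call a block $B$ \emph{clean} if $S$ misses $L\cap B$. Each component of $L$ meets $S$ an even number of times, so at least two of the seven blocks are clean.

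A \emph{marker} is a curve on $S$ that lies in a block and bounds a compressing disk for $S$. This disk may meet $L$. By Lemma~\ref{l:block}, every clean block contains a marker. Markers in different blocks are disjoint, so by strong irreducibility they bound disks on the same side. Since at least two blocks contain markers, all markers bound disks on the same side. Label $S$ by that side.

During a generic isotopy through positions, the set of clean blocks is constant. The surface becomes tangent to the boundary of only one block at a time. At such a moment, a marker in another clean block persists. This proves (a), and shows that the label does not depend on the perturbation.

Let $D$ be a disk for $S$. By an ambient isotopy fixing $L$, we may shrink $D$ and put it anywhere in the interior of $Z_0$. If $D$ is a $V$--disk or a $W$--disk, put it inside a block. Then $\bdy D$ is a marker, which proves (c). If $D$ is reducing, put it outside all the blocks. Then every marker of $S/D$ is a marker of $S$, on the same side, which proves (b).
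\end{proof}

\begin{claim}\label{c:high}
The labelling extends to all positions.
\end{claim}

\begin{proof}
We induct on weight, using connectivity of the set of disks in the spirit of Bachman's topological index \cite{Ba2}. Let $S$ have weight greater than ten. Label each $V$--disk by $\mathbb V$, each $W$--disk by $\mathbb W$, and each reducing disk $D$ by the label of $S/D$. It suffices to show that $S$ has a disk, and that all its disks have the same label. We may then give that label to $S$, and rules (a)--(c) continue to hold.

We first show that disjoint disks $D$ and $E$ have the same label. If neither is reducing, this is the strong irreducibility of $H$. If only $D$ is reducing, then $\bdy E$ misses the subdisk of $S$ bounded by $\bdy D$. So $E$ is a disk of the same kind for $S/D$, and rule (c) for $S/D$ applies.

Suppose both are reducing. The subdisks of $S$ that they cut off are disjoint or nested. If they are disjoint, then $(S/D)/E=(S/E)/D$, and we use rule (b). Otherwise, say $\bdy D$ lies in the subdisk bounded by $\bdy E$. Consider the subdisk of $S/D$ bounded by $\bdy E$. If it meets $L$, then $(S/D)/E=S/E$. If it does not, then together with $E$ it bounds a ball in $Z_0$, and $S/D$ is equivalent to $S/E$. In all cases the labels agree.

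Any two disks on the same side of $S$ are joined by a finite sequence of disks, each disjoint from the next. This is the usual surgery along innermost curves and outermost arcs. By Lemma~\ref{l:ten}, the position $S$ has at least one disk, and if it has disks on both sides then it has disjoint disks on opposite sides. So all of its disks have the same label.
\end{proof}

A generic isotopy of $S$ fails to be transverse to $L$ only at finitely many moments. At each of them two points of $S\cap L$ appear or disappear. Up to equivalence, the position with fewer points is obtained from the other by a reducing disk. So by (a) and (b) all positions have the same label.

On the other hand, we may isotope $H$ so that $V$ is a thin neighborhood of a spine missing $L$. This position has a $V$--disk. Similarly some position has a $W$--disk. This contradicts (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
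Let $S$ be a closed incompressible surface, isotoped to meet $L$ minimally. Then $S\cap Z$ is incompressible in $Z$, and each of its components has positive genus. By Lemma~\ref{l:notame} it has no boundary, so $S$ misses $L$. Now Lemma~\ref{l:block} gives (1).

Statement (2) is Proposition~\ref{p:label} with $M_0=M(\nn)$.

Given an untelescoping, use (1) to move the thin surface off $F$. Then $F$ lies in one of the pieces. By Proposition~\ref{p:label} it is parallel to a component of the thin surface. If $F$ separates, we amalgamate the pieces on each side of that component first, as in \cite[Lemma 3.11]{BSS}. This exhibits the splitting as an amalgamation along $F$. Finally, every splitting of $M(\nn)$ is obtained from an irreducible one by stabilization, and a stabilization of an amalgamation is an amalgamation.
\end{proof}

\begin{corollary}\label{c:hyp}
There are closed hyperbolic 3--manifolds with no strongly irreducible Heegaard splitting. Indeed, for each $g\ge2$ there is a hyperbolic surface bundle with fiber of genus $g$ whose only connected incompressible surface is the fiber, and all of whose Heegaard splittings are obtained from the standard one of genus $2g+1$ by stabilization.
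\end{corollary}

\begin{proof}
Apply Theorem~\ref{t:main} to any $M$ such that $M-F$ contains no incompressible torus. By (1), the Haken manifold $M(\nn)$ contains none either. It is not Seifert fibered. For a Seifert fibered space without incompressible tori has Heegaard genus at most two, and an irreducible splitting of genus two is strongly irreducible, contrary to (2). So $M(\nn)$ is hyperbolic, by Thurston's theorem \cite{Th2}.

In particular take $M=F\times S^1$. Then $M(\nn)$ is a bundle, and by (1) every connected incompressible surface is isotopic to the fiber. By (3), an irreducible splitting is an amalgamation along fibers of splittings of copies of $F\times I$. Splittings of $F\times I$ are standard \cite{ST1}. It follows, as in the proof of \cite[Corollary 3.2]{BS}, that the splitting is the standard one.
\end{proof}

\section{Gluing by powers of a pseudo-Anosov map}

It remains to show that distance cannot take the place of Definition~\ref{d:sc}.

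\begin{theorem}\label{t:pA}
For each $g\ge2$ there are simple 3--manifolds $X$ and $Y$ with boundary $F$ of genus $g$, and a pseudo-Anosov map $\psi$ of $F$, such that $X\cup_{\psi^k}Y$ has a strongly irreducible Heegaard splitting for infinitely many $k>0$.
\end{theorem}

The splittings will come from open books whose binding lies in $X$. We use the following theorem of Casson and Gordon, proved in the appendix of \cite{MS}.

\begin{theorem}[Casson--Gordon]\label{t:CG}
Let $H$ be a weakly reducible Heegaard surface of a closed manifold. Let $K\subset H$ be a curve whose complement in $H$ is incompressible in both handlebodies. Then $H$ is strongly irreducible after $1/n$ surgery on $K$, relative to the framing given by $H$, whenever $|n|\ge6$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t:pA}]
Let $X_0$ be the exterior of the Whitehead link $A\cup K$, where $K$ is the component that crosses itself in the standard five-crossing alternating diagram. Let $a_X\subset X_0$ be the vertical arc at that crossing. Closing up $a_X$ along $K$ gives a loop having linking number $\pm1$ with $A$. Let $Y_0$ be the exterior of the figure eight knot, and $a_Y$ the vertical arc at a crossing of its standard diagram.

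Both manifolds fiber over the circle. The fibers are given by Seifert's algorithm, so each of the two arcs lies in a fiber. The arcs are also edges of the decompositions of the two complements into a regular ideal octahedron and two regular ideal tetrahedra, respectively \cite[Chapter 3]{Th1}. So they are isotopic to embedded geodesics.

Join $\bdy N(K)$ to $\bdy Y_0$ by a thickened torus $T\times I$, matching meridian with meridian and longitude with longitude. The fibrations fit together to give a fibration $\theta$ of
\[E=X_0\cup(T\times I)\cup Y_0\]
over the circle. Join $a_X$ to $a_Y$ by a two-strand braid in $T\times I$, to form an oriented knot $J$ along which $\theta$ is non-decreasing and of positive degree.

The group $H_1(E)$ is free on the meridians $\mu_A$ and $\mu_K$, and $H_1(E,\bdy E)$ is its quotient by $\mu_A$. We have $[J]=\pm\mu_A+d\mu_K$. By winding one strand further in the direction of increasing $\theta$, we arrange that $g$ divides $d$. Then $E$ has a $g$--fold cyclic cover branched along $J$. The degree of $\theta$ on $J$ is $\pm1$ modulo $g$. So the boundary of a fiber has connected preimage, which we call $\ell$.

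The preimage $F$ of $T\times\{\frac12\}$ is a $g$--fold cover of the torus, fully branched over two points. So it has genus $g$. It divides the cover into pieces $X^\circ$ and $Y$. Here $\bdy Y=F$, and $\bdy X^\circ$ consists of $F$ and a torus containing $\ell$.

\begin{claim}
The manifolds $X^\circ$ and $Y$ are simple.
\end{claim}

\begin{proof}
The interior of each is a cover of a cusped hyperbolic manifold, branched along an embedded geodesic. The pulled back metric has cone angle $2\pi g$, so it is complete and locally $\mathrm{CAT}(-1)$. The preimages of small horospherical cusp neighborhoods are locally convex. Hence the universal cover is $\mathrm{CAT}(-1)$, and the cusp neighborhoods are $\pi_1$--injective and lift to disjoint convex sets \cite[Chapter II.4]{BH}. So the manifold is aspherical, hence irreducible, and its boundary is incompressible.

Two different lifts are joined by a unique shortest segment. So no nontrivial covering transformation preserves both, and there are no essential annuli. A subgroup isomorphic to $\ZZ^2$ contains no hyperbolic isometry. Each of its nontrivial elements therefore has arbitrarily small displacement, and so preserves exactly one lift of a cusp neighborhood. These elements commute, so they preserve the same lift. Thus there are no essential tori.
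\end{proof}

We next choose $\psi$. Let $p$ and $q$ be the points of $J$ on $T=T\times\{\frac12\}$. Choose simple loops $\alpha,\beta\subset T-q$ that meet only at $p$, cross there, and along which $\theta$ increases. They freely generate $\pi_1(T-q,p)$.

The loop $\gamma=\alpha^3\beta^3$ fills $T-q$. Indeed, the only non-peripheral essential simple curve having zero algebraic intersection with $\gamma$ is $\alpha\beta$. The complement of that curve carries $\langle\alpha\beta,\beta\alpha\rangle$, whose reduced words contain no cube of a letter. By Kra's theorem \cite{Kr}, pushing $p$ around $\gamma$ gives a pseudo-Anosov map of $(T,\{p,q\})$. Some positive power of it lifts to a pseudo-Anosov map $\psi$ of $F$.

After replacing $\psi$ by its inverse if necessary, $X^\circ\cup_{\psi^k}Y$ is a cover of $E$ branched along a knot $J_k$. This knot is obtained from $J$ by making one strand follow a positive power of $\gamma$ as it crosses $T$. So $\theta$ is non-decreasing along $J_k$, and after a small isotopy it is strictly increasing. Thus $\theta$ lifts to a fibration of $X^\circ\cup_{\psi^k}Y$, whose fiber has boundary $\ell$.

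Let $s_i=s_0+i\ell$, for $i\in\ZZ$, be the slopes that meet $\ell$ once. Let $X_i$ be the Dehn filling of $X^\circ$ along $s_i$. By Thurston's hyperbolization and Dehn filling theorems \cite{Th1,Th2}, applied to the double of $X^\circ$ along $F$, all but finitely many $X_i$ are simple. Fix $i$ so that $X_i$ and $X_{i+6}$ are both simple.

For each $k>0$ the manifold $X_i\cup_{\psi^k}Y$ is an open book with connected binding. The union of two pages is a Heegaard surface $H_k$ containing the binding, and the pages are incompressible in both handlebodies. Passing from $X_i$ to $X_{i+6}$ is $\pm1/6$ surgery on the binding. By Theorem~\ref{t:CG}, the surface $H_k$ is strongly irreducible in at least one of $X_i\cup_{\psi^k}Y$ and $X_{i+6}\cup_{\psi^k}Y$. One of these alternatives occurs for infinitely many $k$, and we take $X$ to be $X_i$ or $X_{i+6}$ accordingly.
\end{proof}

The genus of $H_k$ grows linearly with $k$, so these examples are consistent with Lackenby's theorem.

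\end{document}
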